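\documentclass[11pt,reqno]{amsart}
\usepackage{times,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\title{Exchange dynamics for graph colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A proper $q$-coloring of a graph is a population of $q$ independent sets, and
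recoloring a vertex exchanges one spin between two members of the population.
The Glauber dynamics for colorings is thus a finite version of the exchange
dynamics that Caputo and Sinclair introduced for the Ising model. It is
conjectured to mix rapidly whenever $q\ge\Delta+2$, where $\Delta$ is the
maximum degree. For general graphs the known bounds have remained above
$1.8\Delta$.

We prove that, for large $\Delta$, the dynamics has a spectral gap of the
optimal order $1/n$ on every $n$-vertex graph when $q\ge(1+1/e+\eps)\Delta$,
so in particular when $q\ge1.37\Delta$. On triangle-free graphs
$q\ge(1+\eps)\Delta$ suffices, which settles the asymptotic form of the
conjecture for that class. The proof uses the conservation of one-site
marginals to discard the main interaction between color classes, and treats
what remains as noise. This reduces the problem to a single class, which is a
hard-core model in its uniqueness regime.
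\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree at most
$\Delta\ge1$. The \emph{Glauber dynamics} on the proper $q$-colorings of $G$
repeatedly picks a uniformly random vertex and gives it a uniformly random
color among those absent from its neighborhood. When $q\ge\Delta+2$ it
converges to the uniform distribution. We write $t_{\rm mix}(\eta)$ for the
number of steps needed to come within total variation distance $\eta$ from the
worst initial coloring.

A central conjecture in approximate counting asserts that $t_{\rm mix}$ is
polynomial in $n$ throughout the range $q\ge\Delta+2$. Its asymptotic form asks
for the same when $q\ge(1+\eps)\Delta$ and $\Delta$ is large. Jerrum
\cite{Jer} proved rapid mixing for $q>2\Delta$, and Vigoda \cite{Vig} for
$q>\frac{11}6\Delta$. To our knowledge, the best subsequent bound for general
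graphs is $1.809\Delta$, due to Carlson and Vigoda \cite{CV}. Substantially
smaller constants have required assumptions such as the absence of short
cycles.

We approach the problem through a different kind of process. Caputo and
Sinclair \cite{CS} study an infinite population of Ising configurations in
which two members meet and exchange their spins at a random site. The
frequency of each spin at each site is conserved. Hence any dependence on the
past that has been reduced to single sites is harmless, and only a residual
noise has to be controlled. A coloring is a population of this kind. Its
members are the $q$ color classes, and every site is occupied in exactly one of
them. Exploiting this conservation law leads to our main result.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are constants $C,q_0$ with the following property. If
\[
q\ge(1+1/e+\eps)\Delta+q_0,
\]
then the Glauber dynamics on the $q$-colorings of $G$ has spectral gap at least
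$1/(Cn)$, and $t_{\rm mix}(\eta)\le Cn\,(n\log q+\log(1/\eta))$. If moreover
$\Delta$ and $q$ are fixed, then $t_{\rm mix}(\eta)=O(n\log(n/\eta))$.
\end{theorem}

Here $1+1/e=1.3678\ldots$, and $\Delta$ may grow with $n$. The constant comes
from the uniqueness threshold of the hard-core model, whose fugacity is
asymptotic to $e/\Delta$. Without triangles, a typical vertex has many more
than $q-\Delta$ colors available, and the same method reaches the conjectured
constant.

\begin{theorem}\label{thm:tri}
For every $\eps>0$ there are constants $C,\Delta_0$ with the following
property. If $G$ is triangle-free, $\Delta\ge\Delta_0$ and
$q\ge(1+\eps)\Delta$, then the Glauber dynamics has spectral gap at least
$1/(Cn)$, and $t_{\rm mix}(\eta)\le Cn\,(n\log q+\log(1/\eta))$.
\end{theorem}

By the reduction from counting to sampling in \cite{Jer}, both theorems yield
fully polynomial randomized approximation schemes for the number of
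colorings. They follow from one comparison between colorings and the hard-core
model, Theorem~\ref{thm:transfer}, which also gives an explicit bound in terms
of the spectrum of $G$.

\begin{theorem}\label{thm:eig}
Suppose that the adjacency matrix of $G$ has no eigenvalue below $-\rho$. If
$q\ge\Delta+\max\{2\rho+2,10\sqrt\Delta\}$, then the Glauber dynamics has
spectral gap at least $1/(5n)$.
\end{theorem}

We stress that the conjecture for $q\ge\Delta+2$ remains open, as does its
asymptotic form on general graphs. Also, $q_0$ and $\Delta_0$ are large, so
Theorems~\ref{thm:main} and~\ref{thm:tri} say nothing new for small degrees.

\subsection{Techniques}
In \cite{CS}, the information that determines one member of the population is
followed backwards in time. Exchanges break it into fragments, and fragments of
size one are discarded thanks to the conservation law. The interactions add a
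noise, which is bounded uniformly over configurations and is subcritical. We
keep the separation into one-site terms and uniformly bounded noise. We do not
use the percolation coupling by which \cite{CS} implements it. Our population
has only $q$ members, who meet again and again, and we work in $L^2$ instead.

We split the generator of the dynamics into $q$ pieces, one for each color
class. The pieces turn out to be almost orthogonal: with $s=q-\Delta$, their
harmful correlations have total weight $O(\Delta/s^2)$. Next, after
introducing auxiliary variables, a single class is exactly a hard-core model
with fugacities at most $1/(s-1)$. The other classes still contribute a term of
order one to the gradient of a test function along this class. Up to a small
error, however, that term comes from a sum of one-site functions, and we can
subtract it. The hard-core model then needs no high-temperature assumption,
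only a Poincar\'e inequality.

\subsection{Related work}
The bound $2\Delta$ was also obtained by Salas and Sokal \cite{SS}, and the
constant $11/6$ was first improved in \cite{CDMPP}. On triangle-free graphs,
spectral independence gives rapid mixing above about $1.763\Delta$
\cite{CGSV,FGYZ}. Hayes and Vigoda \cite{HV} reached $(1+\eps)\Delta$ for large
girth and degree $\Omega(\log n)$. Jain, Mizgerd and Vigoda \cite{JMV} recently
proved $O(n\log n)$ mixing at $(1+\eps)\Delta$ for girth at least $7$ and large
constant degree. A preprint of Chen and Liu \cite{CL}, which we quote from
memory, reaches $(1+\eps)\Delta$ for girth at least $5$ by a Bochner-type
argument. If the girth is large in terms of $\Delta$, then $\Delta+3$ colors
suffice \cite{CLMM}. Line graphs, for which one may take $\rho=2$ in
Theorem~\ref{thm:eig}, were treated with $(1+o(1))\Delta$ colors in \cite{WZZ}.

Bounding a spectral gap by expanding the square of the generator is the
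discrete Bochner method of Boudou, Caputo, Dai Pra and Posta \cite{BCDP}; see
\cite{GJ} for a recent application to the hard-core model. Our main external
input is the degree-independent gap for that model proved by Chen, Feng, Yin
and Zhang \cite{CFYZ}, in the uniqueness regime identified by Weitz
\cite{Wei}. The use of the typical number of available colors goes back to Dyer
and Frieze \cite{DF}.

Exchange dynamics for independent sets, and particle systems approximating
them, were developed by Abbaszadeh Minab, Caputo, Chen, Morellini and Sinclair
\cite{ACCMS}. For a mean-field version they prove entropy decay up to the
critical density of Davies and Perkins \cite{DP}, which is asymptotic to
$1/((1+1/e)\Delta)$. A color class has density $1/q$, so
Theorem~\ref{thm:main} reaches the same density asymptotically, with a
population whose size need not grow with $n$.

\subsection{Organization of the paper}
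Section~\ref{sec:prelim} sets up the two models and the link between them.
Section~\ref{sec:general} proves the comparison and deduces
Theorems~\ref{thm:main} and~\ref{thm:eig}. Theorem~\ref{thm:tri} is proved in
Section~\ref{sec:tri}, and Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{List colorings}
Let $N(v)$ be the set of neighbors of $v$, and $N[v]=N(v)\cup\{v\}$. We allow
each vertex a list $L_v\subseteq[q]$ of colors, and assume that the lists have
\emph{slack} $s\ge4$:
\[
|L_v|\ge\deg(v)+s\qquad\text{for all }v\in V.
\]
Ordinary $q$-colorings have slack $q-\Delta$. Fixing the colors of some
vertices leaves an instance with slack $s$ on the remaining ones.

Let $\mu$ be the uniform measure on the set $\Omega$ of proper list colorings.
The symbols $\E$, $\ip\cdot\cdot$ and $\|\cdot\|$ refer to $\mu$. The colors
\emph{available} at $v$ form the set $A_v(\sigma)=L_v\setminus\sigma(N(v))$,
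which contains $\sigma_v$ and has size $a_v(\sigma)\ge s$. For
$c\in A_v(\sigma)$, let $\sigma^{v,c}$ be $\sigma$ with $v$ recolored $c$.

Let $P_v$ denote conditional expectation given the colors outside $v$, and put
\[
D_v={\rm Id}-P_v,\qquad \cL=\sum_vD_v .
\]
Each $D_v$ is an orthogonal projection. It commutes with multiplication by any
function that does not depend on $\sigma_v$, and with $D_u$ if $u\notin N(v)$.
The Glauber dynamics has transition operator ${\rm Id}-\cL/n$, which is
positive semidefinite, and it is irreducible because $s\ge2$. Its spectral gap
is therefore $\gamma/n$, where $\gamma$ is the least positive eigenvalue of
$\cL$. Since $|\Omega|\le q^n$, the standard spectral bound \cite{LP} gives
\begin{equation}\label{eq:mix}
t_{\rm mix}(\eta)\le\bigl\lceil\gamma^{-1}n\,(n\log q+\log(1/\eta))\bigr\rceil .
\end{equation}

\subsection{The conservation law}
Let $\chi_{v,c}$ be the indicator of $\sigma_v=c$, that is, the spin of the
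class $c$ at the site $v$. Recoloring $v$ from $b$ to $c$ exchanges the values
of $\chi_{v,b}$ and $\chi_{v,c}$, and the conservation law reads
$\sum_c\chi_{v,c}=1$. For $f:\Omega\to\mathbb R$ we set
\[
h_v=D_vf,\qquad h_{v,c}=D_v(\chi_{v,c}\,h_v).
\]
The conservation law gives a decomposition by classes,
\begin{equation}\label{eq:cons}
h_v=\sum_ch_{v,c},\qquad \cL f=\sum_c\sum_vh_{v,c}.
\end{equation}
Explicitly, $h_{v,c}(\sigma)=0$ if $c\notin A_v(\sigma)$, and
\begin{equation}\label{eq:hvc}
h_{v,c}(\sigma)=\Bigl(\chi_{v,c}(\sigma)-\frac1{a_v(\sigma)}\Bigr)\,
h_v(\sigma^{v,c})\qquad\text{if }c\in A_v(\sigma).
\end{equation}

\subsection{The hard-core model}
Given fugacities $\lambda_v>0$, the hard-core measure $\nu$ assigns to an
independent set $I$ a probability proportional to $\prod_{v\in I}\lambda_v$. A
vertex $v$ is \emph{free} if $I\cap N(v)=\emptyset$. Given $I\setminus\{v\}$, a
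free vertex $v$ belongs to $I$ with probability
$p_v=\lambda_v/(1+\lambda_v)$. For free $v$ we write
$\nabla_vF=F(I\cup\{v\})-F(I\setminus\{v\})$.

Let $K_G(\lambda)$ be the least constant $K$ such that
\begin{equation}\label{eq:PI}
\Var_\nu F\le K\sum_v\E_\nu\bigl[\ind_{\{v\text{ free}\}}\,
p_v(1-p_v)(\nabla_vF)^2\bigr]
\end{equation}
for every function $F$ and every hard-core measure on an induced subgraph of
$G$ with rational fugacities in $(0,\lambda]$. For a given $\nu$ on $m$
vertices, \eqref{eq:PI} says that its Glauber dynamics has gap at least
$1/(Km)$.

\begin{theorem}[Chen, Feng, Yin and Zhang \cite{CFYZ}]\label{thm:CFYZ}
For every $\delta\in(0,1)$ there is a constant $C(\delta)\ge1$ such that
\eqref{eq:PI} holds with $K=C(\delta)$ for the hard-core measure on any graph
of maximum degree $d\ge3$ with constant fugacity at most
$(1-\delta)\lambda_c(d)$, where $\lambda_c(d)=(d-1)^{d-1}/(d-2)^d$.
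\end{theorem}

Since $C(\delta)$ does not depend on $d$, unequal fugacities can be handled by
a blow-up. Part (ii) of the next lemma is known in closely related forms
\cite{CCCYZ,GJ}; we include the short proof.

\begin{lemma}\label{lem:K}
\emph{(i)} If $\lambda\le1$ and $(\Delta+1)\lambda\le(1-\delta)e$, then
$K_G(\lambda)\le2C(\delta)$.

\emph{(ii)} If the adjacency matrix of $G$ has no eigenvalue below $-\rho$, and
$\rho\lambda<1$, then $K_G(\lambda)\le(1+\lambda)/(1-\rho\lambda)$.
\end{lemma}

\begin{proof}
Both hypotheses pass to induced subgraphs, so we consider $G$ itself.

(i) Write $\lambda_v=k_v\lambda_0$ with integers $k_v\ge4$. Replace each $v$ by
a clique of size $k_v$, and join the cliques of adjacent vertices completely.
The hard-core measure with fugacity $\lambda_0$ on the new graph projects to
$\nu$. The new maximum degree $d\ge3$ satisfies
$\lambda_0d\le(\Delta+1)\lambda\le(1-\delta)e$, while $\lambda_c(d)>e/d$. Thus
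Theorem~\ref{thm:CFYZ} applies to the lift of $F$. On the right side of
\eqref{eq:PI}, the clique of $v$ contributes at most
\[
\E_\nu[\ind_{\{v\in I\}}(\nabla_vF)^2]
=(1+\lambda_v)\,\E_\nu[\ind_{\{v\text{ free}\}}p_v(1-p_v)(\nabla_vF)^2].
\]

(ii) Let $d_v=(1+\lambda_v)(F-\E_\nu[F\mid I\setminus\{v\}])$ and
$\cM F=\sum_vd_v$. The operator $\cM$ is positive semidefinite, and its kernel
consists of the constants. Let $y_v=\lambda_v\nabla_vF$ if
$I\cap N[v]=\emptyset$, and $y_v=0$ otherwise. Then
\[
\E_\nu[F\cM F]=\sum_v\E_\nu y_v^2/\lambda_v,\qquad
\E_\nu d_v^2\ge\E_\nu y_v^2/\lambda_v .
\]
For distinct nonadjacent $u,v$ the two conditional expectations commute, so
$\E_\nu[d_ud_v]\ge0$. For adjacent $u,v$ we have $d_ud_v=y_uy_v$, and the sum
of these terms over ordered pairs is at least $-\rho\sum_vy_v^2$. Hence
$\E_\nu(\cM F)^2\ge(1-\rho\lambda)\E_\nu[F\cM F]$, and all positive eigenvalues
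of $\cM$ are at least $1-\rho\lambda$. Finally, $\E_\nu[F\cM F]$ is at most
$1+\lambda$ times the sum in \eqref{eq:PI}.
\end{proof}

\subsection{A tagged color class}\label{sec:tag}
Fix a color $c$. Sample $\sigma$ from $\mu$ and let $I=\sigma^{-1}(c)$. For each
$v\in I$, independently, choose a replacement color $\tau_v$ uniformly from
$A_v(\sigma)\setminus\{c\}$. For $v\notin I$ set $\tau_v=\sigma_v$. Since $I$ is
independent, $\tau$ is a proper list coloring that does not use $c$. We write
$\sigma=\tau\oplus I$, meaning $\tau$ with the vertices of $I$ recolored $c$.
Expectation with respect to $(\tau,I)$ is denoted by $\hE$.

\begin{lemma}\label{lem:tag}
Given $\tau$, the set $I$ has the hard-core distribution on the subgraph
induced by $\{v:c\in L_v\}$, with fugacities $\lambda_v=1/(a_v(\tau)-1)$.
Moreover, a vertex $v$ of this subgraph is free if and only if
$c\in A_v(\sigma)$. In that case $A_v(\sigma)=A_v(\tau)$ and
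$p_v=1/a_v(\sigma)$.
\end{lemma}

\begin{proof}
A vertex $v$ with $c\in L_v$ is free exactly when no neighbor has color $c$ in
$\sigma$, and then $\sigma$ and $\tau$ agree on $N(v)$. This proves the last two
assertions. Every $\tau\in\Omega$ avoiding $c$, together with every independent
set $I\subseteq\{v:c\in L_v\}$, arises from the unique coloring $\tau\oplus I$.
All vertices of $I$ are free, so the probability of the pair is
$|\Omega|^{-1}\prod_{v\in I}(a_v(\tau)-1)^{-1}$.
\end{proof}

\section{General graphs}\label{sec:general}

Fix a real threshold $r\ge2$, and let $\phi_v$ be the indicator of $a_v\ge r$.
It depends only on the colors in $N(v)$. To a function $f$ we associate
\[
\cE=\ip f{\cL f}=\sum_v\|h_v\|^2,\qquad
\cH=\sum_{u\ne v}\|D_uh_v\|^2,\qquad
\cB=\sum_v\E[(1-\phi_v)h_v^2].
\]
Sums over pairs of vertices or of colors always run over ordered pairs. For
Theorems~\ref{thm:main} and~\ref{thm:eig} we will take $r=s$, in which case
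$\phi_v=1$ and $\cB=0$. Other values of $r$ are needed only in
Section~\ref{sec:tri}.

\begin{theorem}\label{thm:transfer}
Suppose that the lists have slack $s\ge4$, and let $K=K_G(1/(r-1))$. Then, for
every $f$,
\begin{equation}\label{eq:master}
\Bigl(1+\frac2s\Bigr)\|\cL f\|^2\ge\frac{1-1/s}{K}\,(\cE-\cB)
-\frac{16\Delta}{s^2}\,\cE-\frac{2\Delta}s\sqrt{\cB\cE}.
\end{equation}
In particular,
\begin{equation}\label{eq:gap}
\gamma\ge\frac{s-1}{s+2}\cdot\frac1{K_G(1/(s-1))}-\frac{16\Delta}{s^2}.
\end{equation}
\end{theorem}

\subsection{Main ideas of the proof}
Define
\[
T_c=\sum_v\phi_v\,h_{v,c}.
\]
When $r=s$, \eqref{eq:cons} says that $\cL f=\sum_cT_c$. The first step is to
show that $\|\cL f\|^2$ is not much smaller than $\sum_c\|T_c\|^2$. Only
adjacent vertices can make negative contributions to the cross terms. An edge
contributes an amount of order $1/s$ to $\|\cL f\|^2$, but its leading part
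involves a single color and so belongs to $\sum_c\|T_c\|^2$. The noise between
different colors is only $O(1/s^2)$ per edge.

The second step concerns one class. By \eqref{eq:hvc} and Lemma~\ref{lem:tag},
$T_c$ is the divergence, in a hard-core model, of the vector field
$g_v=h_v(\sigma^{v,c})$. If $g$ were a gradient, \eqref{eq:PI} would bound
$\|T_c\|$ from below. The gradient of $f$ is $g_v-b_v$, where $b_v$ is the value
of $h_v$ when $v$ has its replacement color. The term $b_v$ is not small.
However, it hardly depends on the tagged class, which is one member of a large
population. We can therefore cancel it, up to an error controlled by $\cH/s$,
by adding one-site terms to $f$.

\subsection{The noise between classes}
The estimate for a single edge is a finite computation, which we defer to
Section~\ref{sec:edge}.

\begin{lemma}\label{lem:edge}
If $u$ and $v$ are adjacent, then
\begin{align}
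\|D_uh_v\|^2&\le\ip{h_u}{h_v}+\frac3{2s}\bigl(\|h_u\|^2+\|h_v\|^2\bigr),
\label{eq:edge1}\\
\sum_{c\ne c'}\ip{h_{u,c}}{h_{v,c'}}&\ge
-\frac5{s^2}\bigl(\|h_u\|^2+\|h_v\|^2\bigr).\label{eq:edge2}
\end{align}
\end{lemma}

\begin{proposition}\label{prop:noise}
For every $f$,
\begin{align}
\cH&\le\|\cL f\|^2+\frac{3\Delta}s\,\cE,\label{eq:hess}\\
\|\cL f\|^2&\ge\sum_c\|T_c\|^2-\frac{10\Delta}{s^2}\,\cE
-\frac{2\Delta}s\sqrt{\cB\cE}.\label{eq:noise}
\end{align}
\end{proposition}

\begin{proof}
Let $u,v$ be distinct and nonadjacent. Since $D_u$ and $D_v$ commute,
$\ip{h_u}{h_v}=\|D_uh_v\|^2$. Together with \eqref{eq:edge1} and the expansion
$\|\cL f\|^2=\cE+\sum_{u\ne v}\ip{h_u}{h_v}$, this proves \eqref{eq:hess}. For
the same $u,v$, if $\psi\ge0$ depends on neither $\sigma_u$ nor $\sigma_v$, then
for any two colors $c,c'$,
\begin{equation}\label{eq:far}
\begin{split}
\ip{\psi h_{u,c}}{h_{v,c'}}
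&=\ip{\psi D_v(\chi_{u,c}h_u)}{D_u(\chi_{v,c'}h_v)}\\
&=\E\bigl[\psi\,\chi_{u,c}\,\chi_{v,c'}\,(D_uD_vf)^2\bigr]\ge0 .
\end{split}
\end{equation}

Let $S_c=\sum_vh_{v,c}$. By \eqref{eq:cons},
\[
\|\cL f\|^2-\sum_c\|S_c\|^2=\sum_{u,v}\sum_{c\ne c'}\ip{h_{u,c}}{h_{v,c'}} .
\]
The terms with $u=v$ give $\|h_v\|^2-\sum_c\|h_{v,c}\|^2$, which is nonnegative
because $\|h_{v,c}\|\le\|\chi_{v,c}h_v\|$. Distinct nonadjacent pairs contribute
nonnegatively by \eqref{eq:far}. Adjacent pairs contribute at least
$-10\Delta\cE/s^2$ by \eqref{eq:edge2}.

It remains to pass from $S_c$ to $T_c$. We have
\[
\sum_c\|S_c\|^2-\sum_c\|T_c\|^2
=\sum_{u,v}\sum_c\E\bigl[(1-\phi_u\phi_v)\,h_{u,c}h_{v,c}\bigr].
\]
Again the diagonal terms are nonnegative, and so are the nonadjacent ones by
\eqref{eq:far}. For adjacent $u,v$, the product $h_{u,c}h_{v,c}$ vanishes unless
$c\in A_u\cap A_v$, and then neither vertex has color $c$. By \eqref{eq:hvc} and
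the Cauchy--Schwarz inequality,
\[
\Bigl|\sum_ch_{u,c}h_{v,c}\Bigr|
\le\sum_{c\in A_u\cap A_v}\frac{|h_u(\sigma^{u,c})\,h_v(\sigma^{v,c})|}{a_ua_v}
\le\frac1s\sqrt{P_u(h_u^2)\,P_v(h_v^2)} .
\]
Now $1-\phi_u\phi_v\le(1-\phi_u)+(1-\phi_v)$, and
$\E[(1-\phi_u)P_u(h_u^2)]=\E[(1-\phi_u)h_u^2]$. Applying Cauchy--Schwarz once
more, the adjacent pairs contribute at least
$-\frac2s\sqrt{\Delta\cB}\sqrt{\Delta\cE}$.
\end{proof}

\subsection{Discarding the one-site terms}

\begin{proposition}\label{prop:single}
With $K=K_G(1/(r-1))$, for every $f$,
\begin{equation}\label{eq:single}
\sum_c\|T_c\|^2\ge\frac{1-1/s}K\,(\cE-\cB)-\frac2s\,\cH .
\end{equation}
\end{proposition}

\begin{proof}
Fix $c$ and use the variables $(\tau,I)$ of Section~\ref{sec:tag}. Let
$\cG=\{v:c\in L_v,\ a_v(\tau)\ge r\}$, and let $\cF$ be the $\sigma$-algebra
generated by $\tau$ and $I\setminus\cG$. Let $R$ be the set of vertices of $\cG$
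with no neighbor in $I\setminus\cG$. By Lemma~\ref{lem:tag}, given $\cF$ the set
$I\cap\cG$ is hard-core on the subgraph induced by $R$, with rational fugacities
at most $1/(r-1)$. Call $v$ \emph{active} if it lies in $R$ and is free. By the
same lemma, $v$ is active if and only if $c\in A_v(\sigma)$ and
$\phi_v(\sigma)=1$.

Consider families $g=(g_v)$ of functions of $(\tau,I)$, where $g_v$ is defined
when $v$ is active and does not depend on whether $v\in I$. On such families we
use the bilinear form
\[
[g,g']=\sum_v\hE[w_v\,g_vg'_v],\qquad
w_v=\ind_{\{v\text{ active}\}}\,p_v(1-p_v).
\]
If $Y$ does not depend on whether $v\in I$, then
\begin{equation}\label{eq:toggle}
\hE[w_vY]=\hE[\ind_{\{v\text{ active},\,v\in I\}}(1-p_v)Y]
=\hE[\ind_{\{v\text{ active},\,v\notin I\}}\,p_vY].
\end{equation}
For active $v$ define
\[
g_v=h_v(\tau\oplus(I\cup\{v\})),\qquad
b_v=h_v(\tau\oplus(I\setminus\{v\})).
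\]
By \eqref{eq:hvc}, $T_c=\sum_{v\text{ active}}(\ind_{\{v\in I\}}-p_v)\,g_v$.
Averaging over the membership of each $v$ shows that $\hE[T_c\mid\cF]=0$ and
that
\begin{equation}\label{eq:ibp}
\hE[T_c\Psi]=[g,\nabla\Psi]\qquad\text{for every function }\Psi(\tau,I).
\end{equation}

We now choose the test function. For $v\in R$ let
$\ell_v=\hE[b_v\mid\cF,\ v\text{ active}]$, an $\cF$-measurable quantity, and set
\[
\Psi=f(\tau\oplus I)+\sum_{v\in I\cap R}\ell_v,\qquad z_v=b_v-\ell_v .
\]
Since $P_vf$ does not depend on the color of $v$, we have
$\nabla_vf(\tau\oplus I)=g_v-b_v$. Hence $\nabla\Psi=g-z$. By \eqref{eq:ibp},
and by \eqref{eq:PI} applied conditionally on $\cF$,
\[
2[g,g-z]=2\,\hE\bigl[T_c\,(\Psi-\hE[\Psi\mid\cF])\bigr]
\le K\|T_c\|^2+[g-z,g-z].
\]
Rearranging gives
\begin{equation}\label{eq:key}
K\|T_c\|^2\ge[g,g]-[z,z].
\end{equation}
By \eqref{eq:toggle}, $[g,g]=\sum_v\E[\phi_v\chi_{v,c}(1-1/a_v)h_v^2]$. Its sum
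over $c$ is therefore at least $(1-1/s)(\cE-\cB)$.

To bound $[z,z]$, let $E_v$ be the event that $v$ is active and not in $I$. By
\eqref{eq:toggle},
\[
[z,z]\le\frac1s\sum_v\hE[\ind_{E_v}z_v^2].
\]
Given $\cF$ and $E_v$, the set $I\cap\cG$ is hard-core on $R\setminus N[v]$.
Under this law $b_v=h_v(\tau\oplus I)$, and its mean is $\ell_v$. Applying
\eqref{eq:PI} to it and then dropping the indicator of $E_v$, we obtain
\begin{align*}
\hE[\ind_{E_v}z_v^2]
&\le K\sum_{u\notin N[v]}\hE\bigl[w_u\,(\nabla_uh_v(\tau\oplus I))^2\bigr]\\
&\le K\sum_{u\notin N[v]}\E\Bigl[\frac{\ind_{\{c\in A_u\}}}{a_u}
\bigl(h_v(\sigma^{u,c})-h_v(\sigma)\bigr)^2\Bigr],
\end{align*}
where the second line uses the last expression in \eqref{eq:toggle}. Summed over
$c$, the final expectation is the mean square change of $h_v$ under an update
at $u$, which equals $2\|D_uh_v\|^2$. Thus the sum of $[z,z]$ over $c$ is at most
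$2K\cH/s$. Summing \eqref{eq:key} over $c$ completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm:transfer}, \ref{thm:main} and \ref{thm:eig}}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Substitute \eqref{eq:single} into \eqref{eq:noise} and bound $\cH$ by
\eqref{eq:hess}. This gives \eqref{eq:master}. For \eqref{eq:gap}, take $r=s$
and let $f$ be an eigenfunction of $\cL$ with eigenvalue $\gamma$, so that
$\|\cL f\|^2=\gamma\cE$ and $\cB=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $\eps\le1/2$. Define $\delta$ by $1-\delta=1/(1+e\eps)$, and let
$q_0=264\,C(\delta)$. Consider any list instance of maximum degree at most
$\Delta$ and slack $s\ge(1/e+\eps)\Delta+q_0$. Then
$s-1\ge(1/e+\eps)(\Delta+1)$, so Lemma~\ref{lem:K}(i) gives
$K_G(1/(s-1))\le2C(\delta)$. Also $16\Delta/s^2\le16e/s\le44/q_0$. By
\eqref{eq:gap},
\begin{equation}\label{eq:listgap}
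\gamma\ge\frac1{3C(\delta)}-\frac{44}{q_0}=\frac1{6C(\delta)} .
\end{equation}
With \eqref{eq:mix}, this proves the first two assertions.

For the last assertion we use the main theorem of Chen, Liu and Vigoda
\cite{CLV}. It gives $t_{\rm mix}(\eta)=O(n\log(n/\eta))$ for a spin system on a
graph of bounded degree, provided that the following hold uniformly after fixing
the spins of any set of vertices: the dynamics is irreducible; all nonzero
one-site marginals are bounded below; and the measure is spectrally independent,
meaning that
\[
\Var\Bigl(\sum_v\theta_v(\sigma_v)\Bigr)\le C'\sum_v\Var\theta_v(\sigma_v)
\]
for all functions $\theta_v$ and a constant $C'$. Each such conditioning is again
a list instance with slack $s$, so it is irreducible. Given the colors outside
$N[v]$, every color in $L_v$ extends greedily to $N[v]$. Thus the marginals are
at least $q^{-\Delta-1}$. Finally, as observed in \cite{AJKPV}, spectral
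independence follows from the gap. Indeed, for $f=\sum_v\theta_v(\sigma_v)$,
\[
\gamma\Var f\le\sum_v\|D_v\theta_v\|^2\le\sum_v\Var\theta_v(\sigma_v),
\]
and \eqref{eq:listgap} holds for every conditioning.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eig}]
Let $s=q-\Delta$, so that $s\ge10$. By Lemma~\ref{lem:K}(ii),
$K_G(1/(s-1))\le s/(s-1-\rho)\le2$. Hence \eqref{eq:gap} gives
$\gamma\ge\frac38-\frac{16}{100}>\frac15$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:edge}}\label{sec:edge}
It suffices to prove both inequalities conditionally on the colors outside
$\{u,v\}$. Let $U\subseteq L_u$ and $W\subseteq L_v$ be the sets of colors that
these leave available. Write $|U|=k+1$, $|W|=l+1$ and $M=U\cap W$, and note that
$k,l\ge s$. The pair $(\sigma_u,\sigma_v)=(a,b)$ is uniform on
$\{(a,b)\in U\times W:a\ne b\}$. By homogeneity we may compute $\ip\cdot\cdot$
and $\|\cdot\|$ with the counting measure on this set. Put $x=\|h_u\|$ and
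$y=\|h_v\|$, and let $|\cdot|$ also denote the Euclidean norm of a vector indexed
by colors.

Up to an additive constant, $f(a,b)=\alpha(a)+\beta(b)+H(a,b)$, where
$\sum_U\alpha=\sum_W\beta=0$ and $H$ is orthogonal to all functions of $a$ alone
and of $b$ alone. Then
\begin{equation}\label{eq:huv}
h_u=H+\alpha(a)+\tfrac1k\,\alpha(b)\ind_M(b),\qquad
h_v=H+\beta(b)+\tfrac1l\,\beta(a)\ind_M(a).
\end{equation}
We have
\[
x^2\ge\|h_u-H\|^2=(l+1)|\alpha|^2-(1+1/k)\sum_{c\in M}\alpha(c)^2
\ge(l-1)|\alpha|^2,
\]
and similarly for $\beta$. Since $k,l\ge4$,
\begin{equation}\label{eq:ab}
|\alpha|\le\frac{6x}{5\sqrt l},\qquad|\beta|\le\frac{6y}{5\sqrt k},\qquad
|\alpha||\beta|\le\frac{1.44\,xy}s .
\end{equation}
The function $h_u-H$ is orthogonal to $H$ and to all functions of $b$. Hence
\eqref{eq:huv} gives
\begin{equation}\label{eq:total}
\ip{h_u}{h_v}=\|H\|^2+\sum_{c\in M}\alpha(c)\beta(c)+Q,\qquad
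Q=\frac1{kl}\sum_{\substack{a,b\in M\\a\ne b}}\alpha(b)\beta(a).
\end{equation}
As $|M|-1\le\min(k,l)$, we have $|Q|\le|\alpha||\beta|/s\le1.44\,xy/s^2$. In
particular, $\|H\|^2\le\ip{h_u}{h_v}+2xy/s$. Moreover,
$D_uh_v=H+D_u(\beta(a)\ind_M(a)/l)$. The two summands are orthogonal, and the
second has squared norm at most $|\beta|^2/l\le y^2/(2s)$. This proves
\eqref{eq:edge1}.

For \eqref{eq:edge2}, we subtract from \eqref{eq:total} the terms in which the
two colors coincide. By \eqref{eq:hvc}, these add up to
\begin{equation}\label{eq:same}
\sum_c\ip{h_{u,c}}{h_{v,c}}
=\sum_{c\in M}\ \sum_{\substack{a\ne b\\a,b\ne c}}
\frac{h_u(c,b)}{|U\setminus\{b\}|}\,\frac{h_v(a,c)}{|W\setminus\{a\}|}
=\sum_{c\in M}X_cY_c-Q',
\end{equation}
where
\[
X_c=\sum_{b\in W\setminus\{c\}}\frac{h_u(c,b)}{|U\setminus\{b\}|},\qquad
Y_c=\sum_{a\in U\setminus\{c\}}\frac{h_v(a,c)}{|W\setminus\{a\}|},
\]
and $Q'$ corrects for the terms with $a=b$:
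\[
Q'=\frac1{kl}\sum_{\substack{a,c\in M\\a\ne c}}h_u(c,a)\,h_v(a,c),\qquad
|Q'|\le\frac{xy}{s^2}.
\]
Now $|U\setminus\{b\}|$ equals $k$ for $b\in M$, and $k+1$ otherwise. Since
$H(c,\cdot)$ sums to zero, \eqref{eq:huv} yields
$X_c=\frac lk\alpha(c)+\xi_c$ for $c\in M$, with
\[
\xi_c=\frac1{k^2}\sum_{b\in M\setminus\{c\}}\alpha(b)
-\frac1{k(k+1)}\sum_{b\in W\setminus M}h_u(c,b).
\]
Each sum has at most $l$ terms, so
\[
|\xi|\le\frac{l|\alpha|+\sqrt l\,x}{k^2}\le\frac{11\sqrt l}{5k^2}\,x .
\]
Symmetrically, $Y_c=\frac kl\beta(c)+\zeta_c$ with
$|\zeta|\le\frac{11\sqrt k}{5l^2}\,y$. Using \eqref{eq:ab},
\begin{align*}
\Bigl|\sum_{c\in M}\bigl(X_cY_c-\alpha(c)\beta(c)\bigr)\Bigr|
&\le\frac lk|\alpha||\zeta|+\frac kl|\xi||\beta|+|\xi||\zeta|\\
&\le\Bigl(\frac{5.28}{s^2}+\frac{4.84}{s^3}\Bigr)xy\le\frac{6.5\,xy}{s^2}.
\end{align*}
Thus the terms of order $xy/s$ in \eqref{eq:total} and \eqref{eq:same} cancel,
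and
\[
\sum_{c\ne c'}\ip{h_{u,c}}{h_{v,c'}}\ge\|H\|^2-\frac{(6.5+1.44+1)\,xy}{s^2}
\ge-\frac5{s^2}(x^2+y^2).
\]
This proves \eqref{eq:edge2}.\qed

\section{Triangle-free graphs}\label{sec:tri}

We now take $L_v=[q]$ and $s=q-\Delta$, and place the threshold $r$ slightly
above $\Delta/e$. The hard-core models in Proposition~\ref{prop:single} are then
in the uniqueness regime even when $s$ is much smaller than $\Delta/e$. It
remains to show that $\cB$ is small, although $f$ might be concentrated on
colorings where $a_v<r$.

\subsection{Vertices with few available colors}

\begin{lemma}\label{lem:bad}
Let $G$ be triangle-free, $q\ge(1+\eps)\Delta$, $s\ge4$ and
$s(s-1)\ge\Delta$. If $r=(1+\eps/2)\Delta/e$, then, for every $f$,
\[
\cB\le\frac{15}{\eps^2\Delta}\,\bigl(\cE+2\cH\log q\bigr).
\]
\end{lemma}

\begin{proof}
Fix $v$ and condition on all colors outside $N(v)$. Denote the conditional law
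by $\mu'$. Since $N(v)$ is an independent set, its colors are independent under
$\mu'$, and $\sigma_u$ is uniform on a fixed set $A_u$ of size $a_u\in[s,q]$. By
the inequality of arithmetic and geometric means,
\begin{align*}
\E_{\mu'}a_v=\sum_{c\in[q]}\prod_{u\in N(v)}
\Bigl(1-\frac{\ind_{\{c\in A_u\}}}{a_u}\Bigr)
&\ge q\prod_{u\in N(v)}\Bigl(1-\frac1{a_u}\Bigr)^{a_u/q}\\
&\ge q\exp\Bigl(-\frac{\Delta s}{q(s-1)}\Bigr)\ge\frac qe .
\end{align*}
The last step uses $\Delta\le s(s-1)$. Thus
$\E_{\mu'}a_v-r\ge\eps\Delta/(2e)$. Changing the color of one neighbor changes
$a_v$ by at most $1$, so McDiarmid's inequality \cite{McD} gives
\[
\mu'(a_v<r)\le e^{-t},\qquad t=\eps^2\Delta/15 .
\]

The uniform measure on $m\ge4$ points satisfies
\[
\Ent(h^2)\le\frac{\log(m-1)}{1-2/m}\Var h\le2\log m\,\Var h,
\]
by \cite[Appendix]{DS}. Entropy is subadditive over independent coordinates, so
\[
\Ent_{\mu'}(h_v^2)\le2\log q\sum_{u\in N(v)}\E_{\mu'}(D_uh_v)^2 .
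\]
Since $\E_{\mu'}e^{t(1-\phi_v)}\le2$, the variational formula for entropy gives
\[
t\,\E_{\mu'}[(1-\phi_v)h_v^2]\le\Ent_{\mu'}(h_v^2)+(\log2)\,\E_{\mu'}h_v^2 .
\]
Average over the conditioning and sum over $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tri}}
We may assume $\eps\le1/2$. We may also assume $q\le2\Delta$, since for large
$\Delta$ Theorem~\ref{thm:main} covers $q>2\Delta$. Below, $o(1)$ denotes a
quantity that tends to $0$ as $\Delta\to\infty$ with $\eps$ fixed, uniformly in
$G$ and $q$.

Let $r=(1+\eps/2)\Delta/e$, and define $\delta$ by $1-\delta=1/(1+\eps/4)$. For
large $\Delta$ we have $(\Delta+1)/(r-1)\le(1-\delta)e$, so
$K_G(1/(r-1))\le2C(\delta)$ by Lemma~\ref{lem:K}(i). Since $s\ge\eps\Delta$, the
hypotheses of Lemma~\ref{lem:bad} also hold.

Suppose that $\gamma\le1$, as otherwise the bound on the gap is immediate. Let
$f$ be a corresponding eigenfunction, normalized so that $\cE=1$ and
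$\|\cL f\|^2=\gamma$. By \eqref{eq:hess}, $\cH\le1+3/\eps$. Lemma~\ref{lem:bad}
then gives $\cB=o(1)$. As $\Delta/s\le1/\eps$ and $\Delta/s^2=o(1)$, inequality
\eqref{eq:master} becomes
\[
\gamma\ge\frac1{2C(\delta)}-o(1).
\]
The bound on the mixing time follows from \eqref{eq:mix}.\qed

\section{Concluding remarks and open questions}\label{sec:open}

\begin{enumerate}
\item On general graphs, the constant $1+1/e$ enters only through
Lemma~\ref{lem:K}(i). A better bound on $K_G$ for a class of graphs transfers to
colorings at once, as Theorem~\ref{thm:eig} illustrates.

\item The argument of Section~\ref{sec:tri} cannot be extended to all graphs by
counting available colors alone, since in a clique $a_v=q-\Delta$ for every
coloring. One would have to trade large fugacities against the triangles that
produce them. A natural test question involves only the hard-core model. Does
\eqref{eq:PI} hold with a constant depending only on $\eps$ whenever
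$\E_\nu|I\cap N[v]|\le1-\eps$ for every $v$?

\item We obtain $O(n\log n)$ mixing only in Theorem~\ref{thm:main}, and with a
constant that depends on $\Delta$. An entropy version of
Theorem~\ref{thm:transfer} might remove both restrictions.

\item The noise term $16\Delta/s^2$ limits the method to slack of order at least
$\sqrt\Delta$. Reaching $q=\Delta+O(1)$ would require cancellation between the
contributions of different edges.
\end{enumerate}

\end{document}
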